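\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.5cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mb}{\overline{\M}}
\newcommand{\Lb}{\overline{L}}
\newcommand{\Ab}{\overline{A}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\hF}{h_{\mathrm{F}}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\ess}{ess}
\renewcommand{\Im}{\operatorname{Im}}

\title{Essential minima of N\'eron--Tate heights on the modular curves $X_0(N)$ and $X_1(N)$}
\author{Claude}
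\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine asymptotically the threshold in the Bogomolov conjecture for the modular curve $X_0(N)$, where $N$ is square-free and prime to $6$. The essential minimum of the N\'eron--Tate height is $(\frac23+o(1))\log N$. The lower bound is a theorem of Michel and Ullmo, and the known upper bound was twice as large. We also show that Mayer's constant $\frac34$ for $X_1(N)$ is optimal. Consequently the constant in Zhang's inequality between the essential minimum and the admissible self-intersection of the dualizing sheaf cannot be improved.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In this article, we find the height at which the algebraic points of a modular curve of square-free level begin to accumulate in its Jacobian. Let $X$ be a curve of genus $g\ge2$ over a number field, and let $D$ be a divisor of degree one on $X$. We normalize the N\'eron--Tate height $\hat h$ as minus the Arakelov self-intersection, divided by the degree of the field. The \emph{essential minimum} $e(X,D)$ is the infimum of the numbers $x$ such that $\hat h(P-D)\le x$ for infinitely many $P\in X(\Qb)$. The Bogomolov conjecture, proved by Ullmo \cite{Ul}, says that it is positive. Zhang \cite[\S5]{Z93} showed that
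\begin{equation}\label{zhang}
e(X,D)\ge\frac{\omega_a^2}{4(g-1)},
\end{equation}
where $\omega_a^2$ is the normalized admissible self-intersection of the dualizing sheaf. When $(2g-2)D$ is canonical, he also bounded $e(X,D)$ from above by twice the right hand side.

Write $e_0(N)=e(X_0(N),\infty)$ and $e_1(N)=e(X_1(N),\infty)$. For square-free $N$ prime to $6$, Michel and Ullmo \cite{MU} completed the work of Abbes and Ullmo \cite{AU} on the dualizing sheaf of $X_0(N)$. Together with Zhang's inequalities, their results give
\[
\left(\tfrac23-o(1)\right)\log N\le e_0(N)\le\left(\tfrac43+o(1)\right)\log N .
\]
Mayer \cite{Ma} obtained the lower bound $(\frac34-o(1))\log N$ for $e_1(N)$. To our knowledge, the factor two between Zhang's bounds has not been removed for any family of curves.

The difficulty is to produce small points. The fibres of the $j$-function over numbers of bounded height lead to the constant $1$ rather than $\frac23$. There is also no general reason for a lower bound of Zhang's type to be attained. For instance, it is not attained for the Faltings height on $X(1)$, whose essential minimum is studied in \cite{BMR}. We do not construct the points directly. We show that every obstruction to their existence is ruled out by a Hecke correspondence of small degree.

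Our first theorem is about an explicit height on $X_0(N)$. Let $N$ be square-free, and let $P=(E,C)$ be a non-cuspidal point over a number field $K$ over which $E$ is semi-stable. For a place $v$ of $K$, put $n_v=[K_v:\Q_v]/[K:\Q]$ and let $|\cdot|_v$ extend a standard absolute value of $\Q$. Suppose that $v$ lies above a prime $p\mid N$, and let $C_p\subset C$ be the subgroup of order $p$. A N\'eron differential of $E/C_p$ at $v$ pulls back to $\lambda$ times a N\'eron differential of $E$, where $\lambda$ divides $p$. Define $t_v(P)\in[0,1]$ by $|\lambda|_v=p^{t_v(P)-1}$. For $k\in\{1,2\}$ put
\[
h_k(P)=\frac16h(j(E))+\sum_{p\mid N}\sum_{v\mid p}n_v\,t_v(P)^k\log p,\qquad c_1=\frac34,\quad c_2=\frac23,
\]
where $h$ is the absolute logarithmic Weil height.

\begin{theorem}\label{model}
For square-free $N\ge5$ and $k\in\{1,2\}$, the essential minimum of $h_k$ on $X_0(N)$ satisfies
\[
c_k\log N-O(\log\log N)\le\ess(h_k)\le c_k\log N+4\log\log N+O(1).
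\]
\end{theorem}

By a theorem of Balla\"y \cite{Ba}, a larger essential minimum would be witnessed by a modular form of very small adelic norm. The product of its translates under a Hecke correspondence $T_\ell$ is almost as small. Two such forms must have many zeros in common. We use the behaviour of the Faltings height under isogenies to choose $\ell$ so that they share few zeros outside the cusps. Products of Hecke translates are classical, and the identity for Faltings heights that we need is a case of a formula of Autissier \cite{Au}. The cusps are fixed by $T_\ell$ and require a separate argument. There we show that vanishing at a cusp forces a form to be small on a large region of the Riemann surface.

We then prove that $h_2$ bounds the N\'eron--Tate height on $X_0(N)$ from above, up to a small error, and that $h_1$ does the same on $X_1(N)$. This step bounds the local N\'eron pairings by capacities, in the spirit of Bost \cite{Bo}. Earlier comparisons between the $j$-height and the N\'eron--Tate height on $X_0(p)$ are due to Parent \cite{Pa}. The outcome is our main theorem.

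\begin{theorem}\label{main}
For every square-free $N\ge5$, we have
\[
e_0(N)\le\tfrac23\log N+4\log\log N+O(1),\qquad e_1(N)\le\tfrac34\log N+4\log\log N+O(1).
\]
Consequently, as $N\to\infty$ through square-free integers:
\begin{itemize}
\item[(i)] $e_0(N)=(\frac23+o(1))\log N$, if $N$ is prime to $6$;
\item[(ii)] $e_1(N)=(\frac34+o(1))\log N$, if $N$ is odd and divisible by $qr$ for coprime integers $q,r\ge4$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{sharp}
In both families, the ratio of the two sides of \eqref{zhang} tends to $1$. In particular, the constant $\frac14$ in \eqref{zhang} cannot be replaced by a larger absolute constant.
\end{corollary}

The upper bounds are the new part of Theorem~\ref{main}. The conditions on $N$ in (i) and (ii) are those under which the lower bounds were proved in \cite{MU} and \cite{Ma}. All implied constants in the article are absolute.

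\section{Adelic intersection pairing}

Let $X$ be a smooth, projective, geometrically connected curve over $\Q$. For a place $v$, let $X_v$ be the associated Riemann surface or Berkovich curve over $\C_v$. We use the adelic line bundles of Zhang \cite{Z95}. A semipositive adelic line bundle $\Lb$ has an absolute height function $h_{\Lb}$ on $X(\Qb)$, which we extend additively to divisors. It also has a positive curvature measure $c_1(\Lb)_v$ of mass $\deg L$ on each $X_v$. If $\Lb'$ is a difference of semipositive bundles and $s$ is a non-zero rational section of $L'$, then by \cite{CT}
\begin{equation}\label{pairing}
\Lb\cdot\Lb'=h_{\Lb}(\Div s)-\sum_v\int_{X_v}\log\|s\|_v\,c_1(\Lb)_v .
\end{equation}

The essential minimum $\ess(h_{\Lb})$ is defined as in the introduction. The first part of the next proposition is \cite[Theorem 1.10]{Z95}. The second part is Balla\"y's theorem \cite{Ba} that the essential minimum equals the asymptotic maximal slope, combined with Minkowski's theorem.

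\begin{proposition}\label{duality}
Let $\Lb$ be semipositive, with $\deg L>0$.
\begin{itemize}
\item[(i)] We have $\ess(h_{\Lb})\ge\Lb^2/(2\deg L)$.
\item[(ii)] If $\sigma<\ess(h_{\Lb})$, there are $n\ge1$ and a non-zero $s\in H^0(X,L^{n})$ with $\sum_v\log\|s\|_{v,\sup}\le-n\sigma$.
\end{itemize}
\end{proposition}

The following lemma measures how much two small sections must have in common.

\begin{lemma}\label{two}
Let $\Lb$ be semipositive, and let $s_0,s_1\in H^0(X,L^m)$ be non-zero. Suppose that $\|s_i\|_v\le b_v$ on $X_v$, where $b_v=1$ for almost all $v$ and $\sum_v\log b_v=-m\sigma$. Put
\[
F=\min(\Div s_0,\Div s_1),\qquad G_v=\log b_v-\log\max(\|s_0\|_v,\|s_1\|_v)\ge0 .
\]
Then
\[
m\bigl(2\sigma\deg L-\Lb^2\bigr)\le\sigma\deg F-h_{\Lb}(F)-\int_{X_\infty}G_\infty\,c_1(\Lb)_\infty .
\]
\end{lemma}

\begin{proof}
The sections $s_0,s_1$ generate $A=L^m(-F)$ and define a morphism to $\mathbb{P}^1$. Pulling back the metrics that define the Weil height, we get a semipositive bundle $\Ab$ with $h_{\Ab}\ge0$ and $\Ab^2=0$. The canonical section of $\mathcal{O}(F)=L^m\otimes A^{-1}$ has norm $\max(\|s_0\|_v,\|s_1\|_v)$. Hence \eqref{pairing} gives, for every semipositive $\overline B$,
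\[
m\,\Lb\cdot\overline B=\Ab\cdot\overline B+h_{\overline B}(F)+\sum_v\int_{X_v}G_v\,c_1(\overline B)_v+m\sigma\deg B .
\]
The choice $\overline B=\Ab$ shows that $\Lb\cdot\Ab\ge\sigma\deg A=\sigma(m\deg L-\deg F)$. Now take $\overline B=\Lb$, insert this inequality, and discard the integrals at the finite places.
\end{proof}

We also recall the facts that we need about the stable Faltings height $\hF$ of an elliptic curve over $\Qb$. It is bounded below, and by \cite{Si}
\begin{equation}\label{silverman}
12\hF(E)\le h(j(E))+O(1),\qquad h(j(E))\ll\max(1,\hF(E)).
\end{equation}
Let $H\subset E$ be a finite subgroup, and work over a number field over which $H$ is defined and $E$ is semi-stable. At a finite place $v$, a N\'eron differential of $E/H$ pulls back to $\lambda_v(H)$ times one of $E$, and $\lambda_v(H)$ divides $\#H$. Faltings' formula \cite{F83} reads
\begin{equation}\label{isogeny}
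\hF(E/H)=\hF(E)+\tfrac12\log\#H-\delta(H),\qquad\delta(H)=-\sum_{v\nmid\infty}n_v\log|\lambda_v(H)|_v\ge0 .
\end{equation}

\section{Metrics on the bundle of modular forms}

In this section, we realize $6h_k$ as the height attached to a semipositive bundle, up to a bounded error. Here and in the next section $X=X_0(N)$. We put $I=\prod_{p\mid N}(p+1)$, which is the degree of $j\colon X\to\mathbb{P}^1$. There is one cusp of width $w$ for each divisor $w$ of $N$.

\subsection{The metrics of level one}
Let $\M=j^*\mathcal{O}(1)$. The sections of $\M^n$ are the holomorphic modular forms of weight $12n$ on $\Gamma_0(N)$ with rational $q$-expansion. At a finite place we put
\[
\|f\|_v^{\circ}=|f/\Delta^n|_v\max(1,|j|_v)^{-n}.
\]
At a non-cuspidal point $(E,C)$ this is $|f(E,C,\omega)|_v$, where $\omega$ is a N\'eron differential of a semi-stable model. For $\tau$ in the upper half plane, let $y^*(\tau)$ be the maximum of $\Im\gamma\tau$ over $\gamma\in\SL_2(\Z)$. At the infinite place we truncate the Petersson metric:
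\begin{equation}\label{arch}
\|f\|_\infty^{\circ}=|f(\tau)|(\Im\tau)^{6n}\min\bigl(1,100/y^*(\tau)\bigr)^{6n}.
\end{equation}
This metric is continuous at the cusps. It is semipositive, because $-\log\min(y,100)$ is a subharmonic function of $x+iy$. On the set $y^*<100$ its curvature is $\frac3\pi\,dx\,dy/y^2$.

These metrics are pulled back from a fixed adelic metric on $\mathcal{O}(1)$. The resulting bundle $\Mb_\circ$ therefore satisfies
\begin{equation}\label{levelone}
\Mb_\circ^{\,2}=O(I),\qquad h_{\Mb_\circ}(P)=h(j(P))+O(1).
\end{equation}

\subsection{The metrics at the primes dividing the level}
Let $p\mid N$. We write $t_p$ for the function of the introduction, regarded as a function on the non-cuspidal points of $X(\C_p)$. Lengths on $X_p$ are normalized so that the annulus $r<|x|<1$ has length $-\log r$.

\begin{lemma}\label{psi}
The function $\psi=12t_p\log p$ extends continuously to $X_p$, is piecewise affine on a skeleton, and factors through the retraction to it. Moreover:
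\begin{itemize}
\item[(i)] the metric $\|\cdot\|^\circ_pe^{-\psi}$ on $\M$ is semipositive;
\item[(ii)] the measure $c_1(\Mb_\circ)_p$ has mass $I/(p+1)$ on $\{t_p=0\}$ and mass $pI/(p+1)$ on $\{t_p=1\}$;
\item[(iii)] for all but finitely many $u\in(0,12\log p)$, the absolute values of the slopes of $\psi$ at the points of the skeleton where $\psi=u$ have sum $(p-1)I/(p+1)$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $j_p(\tau)=j(p\tau)$. The forms $\Delta(p\tau)$ and $E_4(p\tau)^3$ generate $\M$ and identify it with $j_p^*\mathcal{O}(1)$. This gives a second semipositive model metric
\[
\|f\|'_p=|f/\Delta(p\tau)|_p\max(1,|j_p|_p)^{-1}
\]
on $\M$. Let $\omega$ and $\omega'$ be N\'eron differentials of $E$ and $E/C_p$, and let $\omega'$ pull back to $\lambda\omega$. Then
\[
\frac{\Delta(p\tau)}{\Delta(\tau)}=\Bigl(\frac\lambda p\Bigr)^{12}\frac{\Delta(E/C_p,\omega')}{\Delta(E,\omega)} .
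\]
Since $|\Delta(E,\omega)|_p=\max(1,|j|_p)^{-1}$, and similarly for $E/C_p$, we find $\|\cdot\|'_p=\|\cdot\|^\circ_pe^{-\psi}$. This proves the first assertion and (i).

The measure $c_1(\Mb_\circ)_p$ is the pull-back by $j$ of the Dirac mass at the Gauss point. The elliptic curve over that point has ordinary reduction. One of its $p+1$ subgroups of order $p$ is multiplicative and has $t_p=0$. The other $p$ have $t_p=1$. This proves (ii).

The Atkin--Lehner involution at $p$ exchanges $j$ with $j_p$, and $t_p$ with $1-t_p$. So the curvature of $\|\cdot\|'_p$ has the same two masses in the opposite order. The Laplacian of $\psi$ is the difference of the two curvatures. Its mass on $\{\psi<u\}$ is thus $(p-1)I/(p+1)$, and this mass is the sum of slopes in (iii).
\end{proof}

\begin{definition}
For $k\in\{1,2\}$, let $\Mb_k$ be the bundle $\M$ with the metrics
\[
\|\cdot\|_p=\|\cdot\|^\circ_p\,p^{-6t_p^k}\quad(p\mid N),\qquad\|\cdot\|_v=\|\cdot\|_v^\circ\quad\text{at all other places}.
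\]
\end{definition}

\begin{proposition}\label{self}
The bundle $\Mb_k$ is semipositive, and
\[
6c_k\log N-O(\log\log N)\le\frac{\Mb_k^{\,2}}{2I}\le6c_k\log N+O(1).
\]
Its height is $6h_k(P)+O(1)$ at a non-cuspidal point $P$, and $6\log w+O(1)$ at the cusp of width $w$.
\end{proposition}

\begin{proof}
Fix $p\mid N$ and put $\phi=6t_p^k\log p$. By Lemma~\ref{psi}(i), the metric $\|\cdot\|^\circ_pe^{-\theta\psi}$ is semipositive for $0\le\theta\le1$. For $k=1$ we have $\phi=\psi/2$. For $k=2$ we have
\[
\phi=\max_{0\le\theta\le1}\bigl(\theta\psi-6\theta^2\log p\bigr).
\]
Semipositivity is preserved by finite maxima of the weight functions and by uniform limits. Hence $\Mb_k$ is semipositive.

Multiplying the metric at $p$ by $e^{-\phi}$ increases the self-intersection by $2\int\phi\,c_1(\Mb_\circ)_p-\int(\phi')^2$, where the last integral is taken over the skeleton. By Lemma~\ref{psi}(ii), the first term is $12pI\log p/(p+1)$. Since $d\phi/d\psi=kt_p^{k-1}/2$, Lemma~\ref{psi}(iii) gives
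\[
\int(\phi')^2=\frac{(p-1)I}{p+1}\cdot12\log p\int_0^1\frac{k^2t^{2k-2}}{4}\,dt=\frac{(p-1)I}{p+1}\cdot\frac{3k^2}{2k-1}\log p .
\]
Using \eqref{levelone}, we obtain
\[
\frac{\Mb_2^{\,2}}{2I}=\sum_{p\mid N}\Bigl(4-\frac2{p+1}\Bigr)\log p+O(1),\qquad
\frac{\Mb_1^{\,2}}{2I}=\sum_{p\mid N}\Bigl(\frac92-\frac3{p+1}\Bigr)\log p+O(1).
\]
The stated bounds follow, because $\sum_{p\mid N}(\log p)/p\ll\log\log N$.

The assertions on heights follow from \eqref{levelone}. For the cusp of width $w$, note that the nearby points are the Tate curves with parameter $r^w$, equipped with the subgroup generated by $r$ and $\mu_{N/w}$. There $t_p=1$ if $p\mid w$, and $t_p=0$ otherwise.
\end{proof}

\section{Hecke translates of small sections}

We fix $k$ and write $\Mb=\Mb_k$.

\subsection{The product of the translates}
Let $f\in H^0(X,\M^n)$ be non-zero, and let $\ell\nmid N$ be a prime. Define
\[
f^{(\ell)}(\tau)=\ell^{12n}f(\ell\tau)\prod_{b=0}^{\ell-1}f\Bigl(\frac{\tau+b}\ell\Bigr).
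\]
This is a section of $\M^{n(\ell+1)}$ defined over $\Q$. Its value at $(E,C)$ is the product, over the subgroups $H\subset E$ of order $\ell$, of the pull-backs of the values of $f$ at $(E/H,(C+H)/H)$. If $Z$ is the non-cuspidal part of $\Div f$, then the non-cuspidal part of $\Div f^{(\ell)}$ is $T_\ell Z$.

\begin{lemma}\label{norm}
We have $\|f^{(\ell)}\|_{v,\sup}\le\|f\|_{v,\sup}^{\ell+1}$ at each finite place, and
\[
\|f^{(\ell)}\|_{\infty,\sup}\le\bigl(\ell^{12n}\|f\|_{\infty,\sup}\bigr)^{\ell+1}.
\]
\end{lemma}

\begin{proof}
It suffices to consider non-cuspidal points over $\C_v$, since they are dense. At a finite place, pull-back by an isogeny does not increase the norm of a differential. For $p\mid N$, an $\ell$-isogeny is an isomorphism on N\'eron differentials at $p$, so it preserves $t_p$. This proves the first claim.

At the infinite place, pull-back by an $\ell$-isogeny multiplies the Petersson norm in weight $12n$ by $\ell^{6n}$. Such an isogeny changes $y^*$ by a factor of at most $\ell$. So the last factor in \eqref{arch} costs at most another $\ell^{6n}$.
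\end{proof}

\subsection{The common zeros}
We shall apply Lemma~\ref{two} to $f^{\ell+1}$ and $f^{(\ell)}$. Their common divisor $F$ is the sum of a non-cuspidal part $F^{\circ}$ and a cuspidal part $F^{c}$.

\begin{proposition}\label{common}
Let $N$ be sufficiently large, and suppose that $\sum_v\log\|f\|_{v,\sup}\le0$. Write $m=n(\ell+1)$.
\begin{itemize}
\item[(i)] There is a prime $\ell\nmid N$ with $(\log N)^2<\ell\le2(\log N)^2$ for which $\deg F^\circ\ll mI/\log N$.
\item[(ii)] For any $\ell\nmid N$, and any choice of $b_\infty$ as in Lemma~\ref{two},
\[
h_{\Mb}(F^c)+\int_{X_\infty}G_\infty\,c_1(\Mb)_\infty\ge4.8\,(\log N)\deg F^c-mI .
\]
\end{itemize}
\end{proposition}

The two parts are proved in turn.

\subsubsection{The non-cuspidal contribution}
We say that an elliptic curve $E$ over $\Qb$ \emph{descends at $\ell$} if it has a subgroup $H$ of order $\ell$ with $\hF(E/H)\le\hF(E)-\frac14\log\ell$.

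\begin{lemma}\label{descend}
Let $E$ be an elliptic curve over $\Qb$.
\begin{itemize}
\item[(a)] The sum of $\log\ell$, over the primes $\ell$ at which $E$ descends, is at most $4\hF(E)+O(1)$.
\item[(b)] The curve $E/H$ descends at $\ell$ for all but at most three of the $\ell+1$ subgroups $H$ of order $\ell$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $H_1,\dots,H_r$ have distinct prime orders $\ell_1,\dots,\ell_r$. An isogeny of degree prime to $\ell_i$ is an isomorphism on N\'eron differentials at the places above $\ell_i$. Hence $\delta(H_1+\dots+H_r)=\sum_i\delta(H_i)$. If each $H_i$ lowers the height by at least $\frac14\log\ell_i$, then \eqref{isogeny} gives
\[
\hF\bigl(E/(H_1+\dots+H_r)\bigr)\le\hF(E)-\tfrac14\sum_i\log\ell_i .
\]
The left hand side is bounded below.

(b) We first check that $\prod_H|\lambda_v(H)|_v=|\ell|_v$ at every finite place. At a place of good reduction, this follows from the identity $\Delta^{(\ell)}=\pm\ell^{12}\Delta^{\ell+1}$. For a Tate curve, the subgroup $\mu_\ell$ contributes $|\ell|_v$ and the other subgroups contribute $1$.

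Therefore $\sum_H\delta(H)=\log\ell$, and at most three subgroups have $\delta(H)>\frac14\log\ell$. For each of the others, $\hF(E)\le\hF(E/H)-\frac14\log\ell$ by \eqref{isogeny}. The dual isogeny then shows that $E/H$ descends at $\ell$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{common}(i)]
By \eqref{pairing}, the hypothesis on $f$ and Proposition~\ref{self},
\[
h_{\Mb}(\Div f)\le n\Mb^{\,2}\ll nI\log N .
\]
The height $h_{\Mb}$ is bounded below, and $12\hF(E)\le h_{\Mb}(E,C)+O(1)$ by \eqref{silverman}. Let $Z_\ell$ be the part of $Z$ supported on the points whose elliptic curve descends at $\ell$. Summing Lemma~\ref{descend}(a) over the points of $Z$, with multiplicities, we get
\[
\sum_\ell\deg Z_\ell\cdot\log\ell\ll nI\log N .
\]
The sum of $\log\ell$ over the primes $\ell\nmid N$ in the stated range is $\gg(\log N)^2$. So one of these primes satisfies $\deg Z_\ell\ll nI/\log N$.

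Now $F^\circ=\min((\ell+1)Z,T_\ell Z)$. At the points that descend at $\ell$, we bound $F^\circ$ by $(\ell+1)Z$. At the other points, we bound it by $T_\ell Z$ and use Lemma~\ref{descend}(b). Since $\deg Z\le nI$, this gives
\[
\deg F^\circ\le(\ell+1)\deg Z_\ell+3\deg Z\ll\frac{mI}{\log N}.\qedhere
\]
\end{proof}

\subsubsection{The cuspidal contribution}
Let $\Gamma^*\subset\SL_2(\mathbb{R})$ be the group generated by $\Gamma_0(N)$ and the Atkin--Lehner matrices. Its elements have lower row $(Nr/\sqrt d,\,e\sqrt d)$, with $d\mid N$ and $r,e\in\Z$. Those with $r=0$ act as integral translations, and they form a subgroup $\Gamma_\infty$. The cusp of width $w$ is $W_w\infty$, where $W_w\in\Gamma^*$ acts by $W_wz=\gamma_w(wz)$ for some $\gamma_w\in\SL_2(\Z)$. In the coordinate $z$, a local parameter at this cusp is $e^{2\pi iz}$.

Put $\eta=N^{-5/6}$. The neighbourhoods $\Im z>\eta$ of different cusps overlap, so we remove a small part of each. For $w<1/\eta$, let $\Omega_w$ be the set of $z=x+iy$ such that
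\[
0\le x<1,\qquad\eta<y<1/w,\qquad y^*(wz)<100,\qquad\Im\gamma z\le\eta\ \text{ for all }\gamma\in\Gamma^*\setminus\Gamma_\infty .
\]

\begin{lemma}\label{horo}
The sets $W_w\Omega_w$ map injectively to $X(\C)$ and have disjoint images. If $N$ is large, then for every $y\in(\eta,1/w)$ the set of $x$ with $x+iy\in\Omega_w$ has measure at least $0.97$.
\end{lemma}

\begin{proof}
Suppose that $z\in\Omega_w$ and $z'\in\Omega_{w'}$ satisfy $W_{w'}z'=\gamma W_wz$ with $\gamma\in\Gamma_0(N)$. Since $\Im z'>\eta$, the element $W_{w'}^{-1}\gamma W_w$ lies in $\Gamma_\infty$. Hence $w=w'$ and $z=z'$.

Next fix $y$, and let $\gamma$ have lower row $(Nr/\sqrt d,e\sqrt d)$ with $r\ge1$. The inequality $\Im\gamma z>\eta$ implies
\[
r<\frac{\sqrt d}{N\sqrt{\eta y}}\qquad\text{and}\qquad\Bigl|\frac{Nr}{d}\,x+e\Bigr|<\sqrt{\frac y{d\eta}}\,.
\]
The number $Nr/d$ is an integer. So for given $d$ and $r$, the second inequality has a solution $e\in\Z$ on a set of $x\in[0,1)$ of measure at most $2\sqrt{y/(d\eta)}$. Summing over $r$ gives at most $2/(N\eta)=2N^{-1/6}$ for each $d\mid N$. The total is less than $0.01$ when $N$ is large.

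Finally, $wx$ is uniformly distributed modulo $1$, and $wy<1$. The same count for $\SL_2(\Z)$, with $100$ in place of $\eta$, shows that $y^*(wz)\ge100$ on a set of measure at most $0.02$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{common}(ii)]
Let $m_w$ be the multiplicity in $F$ of the cusp of width $w$. By Proposition~\ref{self}, this cusp contributes $m_w(6\log w+O(1))$ to $h_{\Mb}(F^c)$. If $w\ge1/\eta$, this is at least $4.8\,m_w\log N$ for large $N$.

Suppose that $w<1/\eta$. Let $s$ be $f^{\ell+1}$ or $f^{(\ell)}$, and put $\tilde s=s|_{12m}W_w$. On the line $\Im z=\eta$ we have $y^*(W_wz)=y^*(wz)\le1/(w\eta)\le N$. By \eqref{arch}, it follows that $|\tilde s(z)|\eta^{6m}\le b_\infty N^{6m}$ on this line. The function $\tilde s(z)e^{-2\pi im_wz}$ is periodic and holomorphic at infinity. The maximum principle therefore gives, for $\eta<y<1$,
\[
\|s\|_\infty(W_wz)\le|\tilde s(z)|\,y^{6m}\le b_\infty N^{12m}e^{-2\pi m_w(y-\eta)} .
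\]
Thus $G_\infty(W_wz)\ge2\pi m_w(y-\eta)-12m\log N$.

On $W_w\Omega_w$ the curvature of $\Mb$ is $\frac3\pi\,dx\,dy/y^2$. By Lemma~\ref{horo},
\begin{align*}
\int_{W_w\Omega_w}G_\infty\,c_1(\Mb)_\infty
&\ge5.8\,m_w\int_\eta^{1/w}\frac{y-\eta}{y^2}\,dy-\frac{12m\log N}{\eta}\\
&\ge5.8\,m_w\Bigl(\frac56\log N-\log w-1\Bigr)-12mN^{5/6}\log N .
\end{align*}
We add the height of the cusp. As $5.8\cdot\frac56>4.8$, the sum is at least $4.8\,m_w\log N-12mN^{5/6}\log N$ for large $N$.

Since $G_\infty\ge0$ and the sets $W_w\Omega_w$ have disjoint images, we may sum over $w$. The number of divisors of $N$ is $N^{o(1)}$ and $I\ge N$, so the total error is at most $mI$ for large $N$.
\end{proof}

\subsection{Asymptotics of the essential minimum}

\begin{proof}[Proof of Theorem~\ref{model}]
The lower bound follows from Propositions~\ref{duality}(i) and~\ref{self}. For the upper bound, let $B$ be a large absolute constant, to be chosen below. Essential minima are finite, so we may assume that $N$ is large in terms of $B$. Suppose that
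\[
\ess(h_{\Mb})>\sigma_0:=6c_k\log N+24\log\log N+B .
\]
Proposition~\ref{duality}(ii) provides a non-zero $f\in H^0(X,\M^n)$ with $\sum_v\log\|f\|_{v,\sup}\le-n\sigma_0$. Choose $\ell$ by Proposition~\ref{common}(i), and put $\sigma=\sigma_0-12\log\ell$. As $6c_k\le4.5$, we have
\begin{equation}\label{range}
6c_k\log N+B-12\log2\le\sigma\le4.8\log N .
\end{equation}

By Lemma~\ref{norm}, we can apply Lemma~\ref{two} to $f^{\ell+1}$ and $f^{(\ell)}$ with this $\sigma$. Here we take $b_v=\|f\|_{v,\sup}^{\ell+1}$ at the finite places, and define $b_\infty$ by $\sum_v\log b_v=-m\sigma$. Proposition~\ref{common} and the upper bound in \eqref{range} now give
\[
m\bigl(2\sigma I-\Mb^{\,2}\bigr)\le\sigma\deg F^\circ-h_{\Mb}(F^\circ)+mI\le B'mI,
\]
where $B'$ is absolute and independent of $B$. By Proposition~\ref{self} and the lower bound in \eqref{range}, the left hand side is at least $2mI(B-O(1))$. This is a contradiction once $B$ is large enough. Hence $\ess(h_{\Mb})\le\sigma_0$, and we divide by $6$.
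\end{proof}

\section{Local bounds for N\'eron functions}

From now on, $X$ is either $X_0(N)$ with $k=2$, or $X_1(N)$ with $k=1$. We use the model of $X_1(N)$ that classifies embeddings $\mu_N\hookrightarrow E$, and we write $C$ for the image of the embedding. On both curves the cusp $\infty$ is rational, with local parameter $q$.

Let $P\in X(K)$ be a non-cuspidal point with $j(P)\ne0,1728$. Enlarge $K$ so that $E$ is semi-stable. The function $j-j(P)$ is a local parameter at $P$. For a place $v$ of $K$, let $\g_v$ be a N\'eron function of the divisor $P-\infty$ on $X_v$. It is harmonic away from $P$ and $\infty$, and
\[
\g_v=-\log|j-j(P)|_v+\alpha_v+o(1)\ \text{ at }P,\qquad\g_v=\log|q|_v+\beta_v+o(1)\ \text{ at }\infty .
\]
These conditions determine $\g_v$ up to an additive constant. For potential theory at the finite places, we refer to Thuillier \cite{Th}. The theorem of Faltings and Hriljac \cite{F84,Hr}, with the local pairings regularized by local parameters as in \cite[\S5]{Gr}, states that
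\begin{equation}\label{FH}
\hat h(P-\infty)=\sum_vn_v(\beta_v-\alpha_v).
\end{equation}

Let $\kappa=E_4^2E_6/\Delta=-q\,dj/dq$. It has weight two and does not vanish at $E$. At a finite place put $\|\kappa\|_v=|\kappa(E,\omega)|_v$, where $\omega$ is a N\'eron differential. At an infinite place put $\|\kappa\|_v=|\kappa(\tau)|\Im\tau$. By the definition of the Faltings height,
\begin{equation}\label{kappa}
-\sum_vn_v\log\|\kappa\|_v=2\hF(E)+O(1).
\end{equation}
We write $j_N=j(E/C)$, and we put $t_v=0$ at the finite places not dividing $N$.

\begin{proposition}\label{local}
At a place $v$ above a prime $p$, we have
\[
\beta_v-\alpha_v\le-\log\|\kappa\|_v+t_v^k\log p+\frac2N\log^+|j_N|_v .
\]
At an infinite place the same inequality holds, with $O(1)$ in place of $t_v^k\log p$.
\end{proposition}

The proof occupies the rest of this section, and is divided into four cases. We drop the index $v$. Each case rests on the following form of Lindel\"of's principle.

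\begin{lemma}\label{lind}
Let $\varphi\colon V\to X_v$ be an analytic map with $\varphi(\xi_0)=P$, and suppose that $\g\circ\varphi\ge b$ on $V$. Put $J=j\circ\varphi$.
\begin{itemize}
\item[(a)] If $V$ is the disc $|\xi-\xi_0|<R$, then $\alpha-b\ge\log\bigl(R\,|J'(\xi_0)|\bigr)$.
\item[(b)] If $v\mid p$, if $V$ is the annulus $p^{-1}<|\xi|<1$, and if $|\xi_0|=p^{-t}$, then
\[
\alpha-b\ge\log|\xi_0J'(\xi_0)|+t(1-t)\log p .
\]
\end{itemize}
\end{lemma}

\begin{proof}
We may assume that $J'(\xi_0)\ne0$. The image of $\varphi$ avoids $\infty$, so $\g\circ\varphi-b$ is non-negative and superharmonic. Near $\xi_0$ it equals
\[
-\log|\xi-\xi_0|-\log|J'(\xi_0)|+\alpha-b+o(1).
\]
By the minimum principle, it dominates the Green function of $V$ with pole at $\xi_0$. In case (a), that function is $\log R-\log|\xi-\xi_0|$. In case (b), the point $\xi_0$ retracts to a point that cuts the skeleton into segments of lengths $t\log p$ and $(1-t)\log p$. So the Green function equals $t(1-t)\log p+\log|\xi_0|-\log|\xi-\xi_0|$ near $\xi_0$. Comparing constant terms proves the lemma.
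\end{proof}

\subsection{Case of an infinite place}
Represent $P$ by a point $\tau$ whose imaginary part $y_P$ is maximal in its orbit under $\Gamma_0(N)$, respectively $\Gamma_1(N)$. Put $Y=2y_P+2$. The region $y>Y-1$, taken modulo translations and completed by $\infty$, is a disc embedded in $X(\C)$ that does not contain $P$. Let $b$ be the minimum of $\g$ on the circle $y=Y$. By the minimum principle, $\g\ge b$ outside the disc $y>Y$.

\begin{proof}[Proof of Proposition~\ref{local} at an infinite place]
The function $u=\g+2\pi(y-Y+1)-b$ is harmonic on the disc $y>Y-1$, including its centre. It is non-negative for $Y-1<y\le Y$, and hence on the whole disc. It takes the value $2\pi$ somewhere on the circle $y=Y$. By Harnack's inequality, its value at the centre is bounded. This means that $\beta\le b+2\pi Y+O(1)$.

Every point within hyperbolic distance $\log2$ of $\tau$ has its whole orbit in the region $y\le2y_P$. So $\g\ge b$ on the image of this hyperbolic disc. Map the unit disc conformally onto it, with $0\mapsto\tau$. The derivative at $0$ has absolute value $2y_P/3$, and $|dj/d\tau|=2\pi|\kappa(\tau)|$. Lemma~\ref{lind}(a) gives $\alpha-b\ge\log\|\kappa\|-O(1)$. Therefore
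\[
\beta-\alpha\le-\log\|\kappa\|+4\pi y_P+O(1).
\]
To finish, note that $j_N=j(N\tau)$, so that $2\pi Ny_P\le\log^+|j_N|+O(1)$.
\end{proof}

\subsection{Case of multiplicative reduction}
We begin with a remark that applies at every finite place. The Tate curve with its canonical $\mu_N$ identifies the disc $|q|<1$ with a connected component $U$ of $\{|j|>1\}\subset X_v$. This component has a single boundary point. Suppose that $P\notin U$. Then $\g-\log|q|$ is harmonic on the open disc $U$, hence constant, and $\g=\beta$ at the boundary point. The minimum principle gives
\begin{equation}\label{outside}
\g\ge\beta\quad\text{on }X_v\setminus U\qquad(P\notin U).
\end{equation}

\begin{proof}[Proof of Proposition~\ref{local} for multiplicative reduction]
First let $P\in U$, with parameter $q_0$. Up to a constant, $\g=\log|q|-\log|q-q_0|$ on $U$. Since $|dj/dq|=\|\kappa\|/|q_0|$ at $P$, we get $\alpha=\log\|\kappa\|$ and $\beta=-\log|q_0|$. As $|j_N|=|q_0|^{-N}$, the claim follows.

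Now let $P\notin U$. For some $w\mid N$ and some $\xi_0$ with $0<|\xi_0|<1$, the curve $E$ is the Tate curve with parameter $\xi_0^w$, and $C$ is generated by $\xi_0$ and $\mu_{N/w}$. The level structure is given by powers of $\xi_0$ and roots of unity. Replacing $\xi_0$ by a variable $\xi$ defines a map $\varphi$ from the open unit disc to $X_v$. Its image lies in the component of $\{|j|>1\}$ that contains $P$, so it avoids $U$. We have
\[
|J'(\xi_0)|=|w|\,\|\kappa\|/|\xi_0|\ge|w|\,\|\kappa\| .
\]
Moreover $t\in\{0,1\}$ and $|w|=p^{-t}$. The claim follows from \eqref{outside} and Lemma~\ref{lind}(a).
\end{proof}

\subsection{Case of a smooth point with good reduction}
In the two remaining cases $E$ has good reduction. Let $W$ be the ring of Witt vectors of $\overline{\mathbb{F}}_p$, and let $W[[u]]$ be the universal deformation ring of the reduction of $E$. Under the Kodaira--Spencer isomorphism \cite[\S10.13]{KM}, the form $\kappa$ corresponds to $\pm dj$. With respect to a N\'eron differential of the universal curve, we thus have
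\begin{equation}\label{KS}
dj/du=\text{unit}\cdot\kappa .
\end{equation}

The generic fibre of the deformation space of the reduction of $(E,C)$ maps to $X_0(N)_v$. On any open disc of this fibre, the map lifts to $X_1(N)_v$ with a prescribed value at one point. Indeed, the prime-to-$p$ part of $C$ is constant on the deformation space. If $p\mid N$, the generators of $C_p$ form an \'etale $(\Z/p\Z)^\times$-torsor on the disc. This torsor is trivial because its order is prime to $p$. All these maps take values in $\{|j|\le1\}$. By \eqref{outside}, Lemma~\ref{lind} applies to them with $b=\beta$.

\begin{proof}[Proof of Proposition~\ref{local} when $p\nmid N$ or the reduction is ordinary]
Suppose that $p\nmid N$, or that $C_p$ is multiplicative. Then $t=0$, and $C$ lifts uniquely to every deformation of $E$. The deformation space gives the disc $|u|<1$, and $|dj/du|=\|\kappa\|$ at $P$ by \eqref{KS}. We conclude by Lemma~\ref{lind}(a).

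Otherwise $C_p$ is \'etale, $\lambda$ is a unit, and $t=1$. The kernel of the dual isogeny is multiplicative. So the deformation ring of $(E,C)$ is the deformation ring $W[[u']]$ of $E'=E/C_p$. Differentiating $j(p\tau)$ gives the identity
\[
\frac{dj(E')}{dj(E)}=\frac{\lambda^2}{p}\cdot\frac{\kappa(E',\omega')}{\kappa(E,\omega)} .
\]
Together with \eqref{KS} for $E'$, it shows that $|dj/du'|=\|\kappa\|/p$ at $P$. We apply Lemma~\ref{lind}(a) to the disc $|u'|<1$.
\end{proof}

\subsection{Case of a supersingular point}
Suppose finally that $p\mid N$ and that the reduction is supersingular. By Deligne and Rapoport \cite{DR}, the deformation ring of $(E,C)$ is
\[
R=W[[x,y]]/(xy-p).
\]
It is finite over $W[[u]]$, and \'etale over it after inverting $p$. On the branch $y=0$ the isogeny $E\to E/C_p$ is the Frobenius, and $u$ is a uniformizer. On the branch $x=0$ the dual isogeny is the Frobenius. The generic fibre is the annulus $p^{-1}<|x|<1$. Let $x_0$ be the coordinate of $(E,C)$.

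\begin{proof}[Proof of Proposition~\ref{local} when $p\mid N$ and the reduction is supersingular]
Let $\lambda,\lambda^\vee\in R$ give the actions of the universal isogeny and of its dual on differentials. Then $y$ divides $\lambda$, $x$ divides $\lambda^\vee$, and $\lambda\lambda^\vee=p=xy$. So $\lambda$ is a unit times $y$, and $|x_0|=p^{-t}$.

Consider the derivation $\partial=x\,\partial_x-y\,\partial_y$ of $R$. By \'etaleness, $\partial u$ is invertible in $R[1/p]$. The regular local ring $R$ is factorial, so $\partial u$ is a unit times a monomial in $x$ and $y$. On the branch $y=0$ it vanishes to order exactly one. Hence $\partial u$ is a unit times $x$, and \eqref{KS} gives
\[
|x_0J'(x_0)|=p^{-t}\|\kappa\| .
\]

For $X_1(N)$, we apply Lemma~\ref{lind}(a) to the disc $|x-x_0|<|x_0|$. This gives $\beta-\alpha\le-\log\|\kappa\|+t\log p$. For $X_0(N)$, we apply Lemma~\ref{lind}(b) to the whole annulus and obtain
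\[
\beta-\alpha\le-\log\|\kappa\|+\bigl(t-t(1-t)\bigr)\log p=-\log\|\kappa\|+t^2\log p .
\]
This completes the proof of the proposition.
\end{proof}

\section{Global bounds for the N\'eron--Tate height}

We keep the notation of the previous section. On $X_1(N)$, we write $h_1(P)$ for the value of $h_1$ at the image of $P$ in $X_0(N)$.

\begin{lemma}\label{compare}
For every non-cuspidal $P\in X(\Qb)$ with $j(P)\ne0,1728$, we have
\[
\hat h(P-\infty)\le\bigl(1+O(1/N)\bigr)h_k(P)+O(1).
\]
\end{lemma}

\begin{proof}
Sum Proposition~\ref{local} over all places. By \eqref{FH} and \eqref{kappa},
\[
\hat h(P-\infty)\le2\hF(E)+\sum_{p\mid N}\sum_{v\mid p}n_vt_v^k\log p+\frac2Nh(j_N)+O(1).
\]
The first two terms add up to at most $h_k(P)+O(1)$, by \eqref{silverman}. By \eqref{silverman} and \eqref{isogeny}, we also have $h(j_N)\ll h_k(P)+\log N$.
\end{proof}

For the lower bounds we use the following known estimates. The first is due to Michel and Ullmo \cite{MU}, building on \cite{AU}, and the second to Mayer \cite{Ma}. In both cases the Arakelov self-intersection of the dualizing sheaf is asymptotic to $3g\log N$. The passage to $\omega_a^2$ subtracts $(\frac13+o(1))g\log N$ in the first case, and $o(g\log N)$ in the second.

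\begin{proposition}\label{known}
Let $N\to\infty$ through square-free integers.
\begin{itemize}
\item[(i)] If $N$ is prime to $6$, then $\omega_a^2\ge(\frac83-o(1))g\log N$ for $X_0(N)$.
\item[(ii)] If $N$ is odd and divisible by $qr$ for coprime integers $q,r\ge4$, then $\omega_a^2\ge(3-o(1))g\log N$ for $X_1(N)$.
\end{itemize}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{main} and Corollary~\ref{sharp}]
By Theorem~\ref{model}, infinitely many non-cuspidal points of $X_0(N)$ satisfy
\[
h_k(P)\le c_k\log N+4\log\log N+O(1).
\]
We discard the finitely many with $j\in\{0,1728\}$. When $k=1$, we lift the others to $X_1(N)$. Lemma~\ref{compare} shows that their N\'eron--Tate heights satisfy the same bound. This proves the two inequalities of Theorem~\ref{main}.

Under the hypotheses of (i) or (ii), Proposition~\ref{known} and \eqref{zhang} now give
\[
(c_k-o(1))\log N\le\frac{\omega_a^2}{4(g-1)}\le e(X,\infty)\le(c_k+o(1))\log N .
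\]
The two asymptotic formulas and the corollary follow.
\end{proof}

\end{document}
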